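\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\de}{\,\mathrm d}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\aN}{\mathfrak a_N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\BEC}{\mathrm{BEC}}

\begin{document}

\title{Matching bounds for the grand canonical free energy of the Bose gas in the Gross--Pitaevskii limit for general interaction potentials}
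\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the homogeneous Bose gas in the Gross--Pitaevskii limit at temperatures of the order of the critical temperature. Boccato, Deuchert and Stocker, and for general potentials Caporaletti and Deuchert, proved an upper bound for its grand canonical free energy that resolves the order $N^{2/3}$. We prove the matching lower bound. Our expansion has a two-sided remainder of order $N^{1/3}(\log N)^C$, which also improves the remainder $N^{11/18}$ in the upper bound. It allows for hard cores and is uniform across the critical point. In the condensed phase we further show that the condensate of the Gibbs state is distributed according to a one-mode $\Phi^4$ theory. The proof expresses the partition function through coherent states with momenta up to the thermal scale and computes their Gibbs weights with a convergent Mayer expansion.
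\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{Background and summary}

Experiments on Bose--Einstein condensation (BEC) are carried out with dilute trapped gases, in which collisions are rare but strong. The Gross--Pitaevskii (GP) limit models this situation: $N$ particles in a region of unit size interact with a scattering length of order $1/N$. At zero temperature this limit is well understood. The leading order of the energy was found in \cite{LSY}, condensation was proved in \cite{LS}, and Bogoliubov's predictions for the low-lying spectrum were confirmed in \cite{BBCS}.

Less is known at temperatures of the order $N^{2/3}$ of the critical temperature, where a positive fraction of the particles is thermally excited. The BEC phase transition was established in \cite{DSY} for trapped gases and in \cite{DS} on the torus. The latter work determines the canonical free energy up to $o(N)$, that is, it identifies the leading contribution of the interaction.

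The corresponding term in the thermodynamic limit is due to Seiringer \cite{Sei} and Yin \cite{Yin}, see also the more recent upper bound \cite{BBCD}. Second order expansions in that limit are known for the ground state energy \cite{YY,FS,BBCOS} and for the free energy far below the critical temperature \cite{HHNST,HHST,FJGMOT}.

For the grand canonical gas in the GP limit, Boccato, Deuchert and Stocker \cite{BDS} proved an upper bound with two further terms, of orders $N^{2/3}\log N$ and $N^{2/3}$. The first comes from the number fluctuations of the condensate and the second from Bogoliubov theory. Caporaletti and Deuchert \cite{CD} extended the bound to general repulsive potentials, with a remainder of order $N^{11/18}$, and conjectured that it is sharp up to $o(N^{2/3})$. For regular potentials of positive type in the mean-field limit, the free energy and the Gibbs state have since been determined at this precision by Deuchert, Nam and Napi\'orkowski \cite{DNN}, see also \cite{DNR}. In the GP limit we know of no lower bound that resolves either term, for any nonzero potential.

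In this article we prove the conjecture of \cite{CD} for the class of potentials considered there. The remainder, in both directions, is of order $N^{1/3}$ up to logarithms.

\subsection{Notation}

The letters $C,c$ stand for positive constants that may depend on the potential and on the interval $[\kappa_1,\kappa_2]$ in Theorem~\ref{thm:main}, but not on $N$. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. We set $\ell=\log N$ and write $a=\tO(b)$ if $|a|\le C\ell^Cb$. The parameter $N$ is always assumed to be large.

The unit torus is $\Lambda=\mathbb R^3/\mathbb Z^3$, and $\Lambda^*=2\pi\mathbb Z^3$, $\Lambda_+^*=\Lambda^*\setminus\{0\}$. On $\mathbb C$, the symbol $\mathrm dz$ denotes Lebesgue measure divided by $\pi$.

\subsection{The grand canonical free energy}

Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and supported in $\{|x|\le R_0\}$, and let $\mathfrak a$ be its scattering length. Then $V_N=N^2V(N\cdot)$ has scattering length $\aN=\mathfrak a/N$. The Hamiltonian
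\[
H_n=-\sum_{i=1}^n\Delta_i+\sum_{1\le i<j\le n}V_N(x_i-x_j)
\]
is defined in $L^2(\Lambda^n)$ by its closed quadratic form on the $H^1$ functions with finite potential energy. If these are not dense, as for a hard core, we set $e^{-tH_n}=0$ on their orthogonal complement. On the bosonic Fock space $\mathfrak F=\bigoplus_nL^2_{\mathrm s}(\Lambda^n)$ we have $\mathcal H_N=\bigoplus_nH_n$, the number operator $\cN$, and the creation and annihilation operators $a^*(f)$, $a(f)$. We write $a_p=a(e^{\mathrm ip\cdot x})$.

The free energy at temperature $T=1/\beta$ is
\[
F(\beta,N)=\inf\big\{\tr[\mathcal H_N\Gamma]+T\tr[\Gamma\log\Gamma]\ \big|\ \Gamma\ge0,\ \tr\Gamma=1,\ \tr[\cN\Gamma]=N\big\}.
\]
Let $Z(\mu)=\tr e^{-\beta(\mathcal H_N-\mu\cN)}$ and $G_\mu=Z(\mu)^{-1}e^{-\beta(\mathcal H_N-\mu\cN)}$. We will see that the concave function $\mu\mapsto\mu N-T\log Z(\mu)$ has a critical point $\mu_N$. The state $G_{\mu_N}$ then has expected particle number $N$, and the Gibbs variational principle gives
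\begin{equation}\label{eq:Legendre}
F(\beta,N)=\mu_NN-T\log Z(\mu_N).
\end{equation}

\subsection{The ideal Bose gas on the torus}

We consider $\beta=\kappa\beta_{\mathrm c}$ with $\beta_{\mathrm c}=\frac1{4\pi}(N/\zeta(3/2))^{-2/3}$ and $\kappa\sim1$. For $\nu\le0$, the grand potential and the particle number of the nonzero modes are
\[
\Phi_+(\nu)=T\sum_{p\in\Lambda_+^*}\log\big(1-e^{-\beta(p^2-\nu)}\big),\qquad
N_+(\nu)=-\Phi_+'(\nu)=\sum_{p\in\Lambda_+^*}\frac1{e^{\beta(p^2-\nu)}-1}.
\]
Comparison with an integral and the bound $e^x(e^x-1)^{-2}\le x^{-2}$ give
\begin{equation}\label{eq:ideal}
N_+(\nu)\sim e^{\beta\nu}N,\qquad 0\le N_+'(\nu)\lesssim T.
\end{equation}
The chemical potential $\mu_0<0$ and the condensate number $N_0=(e^{-\beta\mu_0}-1)^{-1}$ are fixed by $N_0+N_+(\mu_0)=N$. We always have $N_0\gtrsim1$ and $|\mu_0|\le T/N_0$. Moreover, $N_0\sim N$ for fixed $\kappa>1$ and $N_0\sim1$ for fixed $\kappa<1$. The free energy of the ideal gas is $F_0=F_0^{\BEC}+F_0^+$, where
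\[
F_0^{\BEC}=T\log(1-e^{\beta\mu_0})+\mu_0N_0,\qquad F_0^+=\Phi_+(\mu_0)+\mu_0(N-N_0).
\]

\subsection{Main results}

Following \cite{BDS,CD}, we describe the interacting condensate by the probability density
\[
g(z)=\frac1{Z^{\BEC}}\exp\big(-\beta(4\pi\aN|z|^4-\lambda_*|z|^2)\big),\qquad z\in\mathbb C.
\]
Here $Z^{\BEC}$ normalizes $g$, and $\lambda_*\in\mathbb R$ is fixed by $\int|z|^2g(z)\de z=N_0$. We also define
\[
F^{\BEC}=\lambda_*N_0-T\log Z^{\BEC},\qquad
\cB(u)=\frac12\sum_{p\in\Lambda_+^*}\Big[\frac u{p^2}-\log\Big(1+\frac u{p^2}\Big)\Big]\quad(u\ge0).
\]

\begin{theorem}\label{thm:main}
Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial, compactly supported and not zero almost everywhere, and let $0<\kappa_1<\kappa_2<\infty$. As $N\to\infty$ with $\beta=\kappa\beta_{\mathrm c}$, we have, uniformly in $\kappa\in[\kappa_1,\kappa_2]$,
\begin{equation}\label{eq:main}
\begin{split}
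F(\beta,N)={}&F_0^++8\pi\aN N^2+\min\{F^{\BEC}-8\pi\aN N_0^2,\,F_0^{\BEC}\}\\
&-\frac1{2\beta}\sum_{p\in\Lambda_+^*}\Big[\frac{16\pi\aN N_0}{p^2}-\log\Big(1+\frac{16\pi\aN N_0}{p^2}\Big)\Big]+\mathcal O\big(N^{1/3}(\log N)^C\big).
\end{split}
\end{equation}
\end{theorem}

Away from the critical point the expansion simplifies.

\begin{corollary}\label{cor:main}
Let $V$ be as in Theorem~\ref{thm:main}. For fixed $\kappa>1$,
\[
F(\beta,N)=F_0^++4\pi\aN(2N^2-N_0^2)+\frac{\log(4\beta\aN)}{2\beta}-\frac{\cB(16\pi\aN N_0)}\beta+\tO(N^{1/3}).
\]
For fixed $\kappa<1$ we have $F(\beta,N)=F_0+8\pi\aN N^2+\tO(N^{1/3})$.
\end{corollary}

The remainder is much smaller than $T$, and the proof therefore also gives information on the Gibbs state. We factorize $\mathfrak F=\mathfrak F_0\otimes\mathfrak F_+$ into the mode $p=0$ and the other modes, and denote by $|z\rangle\in\mathfrak F_0$ the normalized coherent state with $a_0|z\rangle=z|z\rangle$.

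\begin{theorem}\label{thm:state}
Let $V$ be as in Theorem~\ref{thm:main} and fix $\kappa>1$. Then $\mu_N=8\pi\aN(2N-N_0)+\tO(N^{-1/3})$ and
\[
\int_{\mathbb C}\big|\tr[(|z\rangle\langle z|\otimes\mathds1)G_{\mu_N}]-g(z)\big|\de z=\tO(N^{-1/6}).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem~1.1 of \cite{CD} is the inequality ``$\le$'' in \eqref{eq:main} with remainder $\mathcal O(N^{11/18})$. The reverse inequality, up to $o(N^{2/3})$, is the conjecture in \cite[Remark~1.4, part~10]{CD}. We prove both inequalities at once, without using the bounds of \cite{BDS,CD}.

\item The parameter $\kappa$ in Theorem~\ref{thm:main} may depend on $N$. In particular, the window $N_0\sim N^{5/6}$, in which the self-interaction of the condensate becomes relevant, is covered.

\item Theorem~\ref{thm:state} solves the problem posed in \cite[Remark~1.4, part~4]{CD}. In the mean-field limit the stronger statement of a trace norm approximation of the Gibbs state is known \cite{DNN}.

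\item Formal second order perturbation theory produces terms of size $\aN^2T^{7/2}\sim N^{1/3}$, up to a logarithm. We therefore expect that the exponent $1/3$ in \eqref{eq:main} is optimal, but we do not prove this. We also do not treat the canonical ensemble or the limit $\kappa\to\infty$.

\item Several of our tools have a long history. Cluster expansions in the Feynman--Kac representation go back to Ginibre \cite{Gin}, and we use the convergence theorem of Ueltschi \cite{Uel}. The usual expansion in closed loops is limited to the non-condensed phase. We expand in open paths of duration $\beta$ instead. Such a path meets another one with probability of order $N^{-2/3}$, whether or not there is a condensate. Effective actions of the form found in Proposition~\ref{prop:Mayer} were derived for weakly coupled lattice bosons by Balaban, Feldman, Kn\"orrer and Trubowitz \cite{BFKT}. For classical field limits of mean-field gases see \cite{LNR,FKSS}. Section~\ref{sec:field} follows the scheme of Nelson's argument \cite{Nel}. Lemma~\ref{lem:Ruelle} is a bound of Ruelle type \cite{Rue}. Pointwise comparison of heat kernels, and the relation between the two-body heat kernel and the scattering length, appear in \cite{SU,LaS}.
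\end{enumerate}
\end{remark}

\subsection{Outline of the article}

In Section~\ref{sec:coherent} we compute the expectation of $e^{-\beta(\mathcal H_N-\mu\cN)}$ in coherent states whose field has bounded momenta and is not too large. Microscopic correlations are created by the semigroup itself, so we never have to insert them by hand. In Section~\ref{sec:field} we integrate over these fields, which gives a lower bound for $Z(\mu)$. In Section~\ref{sec:apriori} we show that this integral exhausts $Z(\mu)$ up to a relative error $\tO(N^{-1/3})$. The main point is that, with high probability, the interacting Gibbs state contains no particle at all above the momentum cutoff. Section~\ref{sec:proof} concludes the proofs.

Three technical arguments are deferred. Appendix~\ref{app:two} treats the two-body problem, Appendix~\ref{app:large} excludes large particle numbers, and Appendix~\ref{app:Legendre} optimizes over the chemical potential.

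\section{The Gibbs weight of a coherent state}\label{sec:coherent}

\subsection{Choice of the parameters}

We abbreviate $h=4\pi\aN\sim N^{-1}$. The chemical potential is parametrized by $\lambda\in I=[-AT,A]$, where the large constant $A$ is fixed in Lemma~\ref{lem:Legendre}:
\begin{equation}\label{eq:mu}
\nu=\min\{\lambda,0\},\qquad\lambda_+=\max\{\lambda,0\},\qquad\mu=\mu(\lambda)=\lambda+4hN_+(\nu).
\end{equation}
The map $\lambda\mapsto\mu(\lambda)$ is continuous and strictly increasing, and $0\le\mu-\nu\le C$. All estimates in Sections~\ref{sec:coherent}--\ref{sec:apriori} are uniform in $\lambda\in I$.

Let $K=\ell\beta^{-1/2}$, $P=\{p\in\Lambda^*\mid|p|_\infty\le K\}$ and $P_+=P\setminus\{0\}$. The plane waves with momenta in $P$ and $P_+$ span the spaces $\fh$ and $\fh_+$, respectively. On $\fh$ we use the measure $\mathrm d\phi=\prod_{p\in P}\mathrm d\hat\phi(p)$. We write $\phi=z+\psi$ with $z\in\mathbb C$, $\psi\in\fh_+$, and define
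\[
\cG_+=\{\psi\in\fh_+\mid\|\psi\|_\infty^2\le N\ell^8\},\qquad
\cG=\{z+\psi\mid|z|^2\le N\ell^8,\ \psi\in\cG_+\}.
\]
The set $\cG$ contains every $\phi\in\fh$ with $\|\phi\|_\infty^2\le N\ell^8/4$.

\begin{lemma}\label{lem:sup}
Let $k=\lceil\ell\rceil$ and let $\mathsf m$ be a measure on $\fh$ with $\int|\phi(x)|^{2k}\de\mathsf m\le(CkN\ell^6)^k$ for all $x\in\Lambda$. Then $\mathsf m(\|\phi\|_\infty^2>N\ell^8/4)\le N^{-4}$.
\end{lemma}
\begin{proof}
By Bernstein's inequality $\|\nabla\phi\|_\infty\lesssim K\|\phi\|_\infty$, we have $|\phi|\ge\|\phi\|_\infty/2$ on a ball of radius $c/K$. Hence $\|\phi\|_\infty^{2k}\lesssim4^kK^3\int_\Lambda|\phi|^{2k}$. Markov's inequality bounds the measure in question by $K^3(C/\ell)^k\le N^{-4}$.
\end{proof}

With the coherent states $\Omega_\phi=e^{-\|\phi\|_2^2/2}\bigoplus_n(n!)^{-1/2}\phi^{\otimes n}$ we define
\[
q(\phi)=\langle\Omega_\phi,e^{-\beta(\mathcal H_N-\mu\cN)}\Omega_\phi\rangle\ge0,\qquad Z_\cG=\int_\cG q(\phi)\de\phi.
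\]
Let $\cN^>=\sum_{p\notin P}a_p^*a_p$. The completeness relation for coherent states reads
\begin{equation}\label{eq:complete}
\int_\fh|\Omega_\phi\rangle\langle\Omega_\phi|\de\phi=\Pi\coloneqq\mathds1(\cN^>=0).
\end{equation}
In particular, $Z_\cG\le Z(\mu)$.

\subsection{The Feynman--Kac formula and the two-body problem}

Let $\mathsf W$ be the law of Brownian motion on $\Lambda$ with generator $\Delta$ and uniformly distributed starting point. The Feynman--Kac formula states that
\begin{equation}\label{eq:FK}
\langle\Psi,e^{-tH_n}\Psi'\rangle=\int\overline{\Psi(\omega(0))}\,\Psi'(\omega(t))\prod_{i<j}e^{-\int_0^tV_N(\omega_i(t')-\omega_j(t'))\de t'}\de\mathsf W^{\otimes n}(\omega).
\end{equation}
It holds for all our potentials, with $e^{-\infty}=0$. Indeed, by monotone convergence of forms \cite{Sim}, $e^{-tH_n}$ is the strong limit of the semigroups for the potentials $\min\{V,k\}$ as $k\to\infty$.

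The scattering length enters through the operator $d_\tau=e^{\tau(\Delta_1+\Delta_2)}-e^{-\tau H_2}$ on $L^2(\Lambda^2)$. The following lemma is proved in Appendix~\ref{app:two}. We write $\phi_t=e^{t\Delta}\phi$.

\begin{lemma}\label{lem:two}
For $\phi\in\fh$ and $0<\tau\le\beta$ we have $\|d_\tau\phi^{\otimes2}\|_2=\tO(N^{-7/6})\|\phi\|_\infty^2$ and
\[
\langle\phi^{\otimes2},d_\tau\phi^{\otimes2}\rangle=2h\int_0^\tau\!\!\int_\Lambda\overline{\phi_t}^{\,2}\phi_{\tau-t}^2\de x\de t+\tO(N^{-7/3})\|\phi\|_\infty^4.
\]
\end{lemma}

\subsection{The Mayer expansion}

\begin{proposition}\label{prop:Mayer}
Uniformly in $\phi\in\cG$,
\[
\log q(\phi)=-\|\phi\|_2^2+e^{\beta\mu}\langle\phi,\phi_\beta\rangle-e^{2\beta\mu}h\int_0^\beta\!\!\int_\Lambda\overline{\phi_t}^{\,2}\phi_{\beta-t}^2\de x\de t+\tO(N^{-1/3}).
\]
\end{proposition}

The proof uses the following result \cite[Theorem~1]{Uel}. Let $\mathsf m$ be a finite complex measure and $\mathsf f$ a measurable symmetric function of two variables with $|1+\mathsf f|\le1$. Assume that a function $\alpha\ge0$ satisfies $\int e^\alpha\de|\mathsf m|<\infty$ and
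\begin{equation}\label{eq:KP}
\int|\mathsf f(\omega,\omega')|e^{\alpha(\omega')}\de|\mathsf m|(\omega')\le\alpha(\omega)\quad\text{for all }\omega.
\end{equation}
Let $\varphi_1=1$ and $\varphi_n=\frac1{n!}\sum_\gamma\prod_{\{i,j\}\in\gamma}\mathsf f(\omega_i,\omega_j)$, where $\gamma$ runs over the connected graphs on $\{1,\dots,n\}$. Then
\begin{equation}\label{eq:cluster}
\sum_{n\ge0}\frac1{n!}\int\prod_{i<j}(1+\mathsf f(\omega_i,\omega_j))\de\mathsf m^{\otimes n}=\exp\Big(\sum_{n\ge1}\int\varphi_n\de\mathsf m^{\otimes n}\Big),
\end{equation}
and $\sum_{n\ge1}\int|\varphi_n|\de|\mathsf m|^{\otimes n}\le\int e^\alpha\de|\mathsf m|$.

\begin{proof}[Proof of Proposition~\ref{prop:Mayer}]
By \eqref{eq:FK}, $e^{\|\phi\|_2^2}q(\phi)$ equals the left-hand side of \eqref{eq:cluster} for
\[
\mathrm d\mathsf m(\omega)=e^{\beta\mu}\overline{\phi(\omega(0))}\phi(\omega(\beta))\de\mathsf W(\omega),\qquad
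\mathsf f(\omega,\omega')=e^{-\int_0^\beta V_N(\omega(t)-\omega'(t))\de t}-1.
\]
To check \eqref{eq:KP}, let $t_0=0$, let $t_k$ be the first time after $t_{k-1}$ at which $\omega$ has distance $1/N$ from $\omega(t_{k-1})$, and set $J(\omega)=\#\{k\ge0\mid t_k\le\beta\}$. The increments $t_k-t_{k-1}$ are independent and identically distributed. By scaling, $\int e^{-N^2t_1}\de\mathsf W=e^{-c}$ with $c>0$ independent of $N$. Thus $\mathsf W(J>k)=\mathsf W(t_k\le\beta)\le e^{\beta N^2-ck}$. Since $\beta N^2\to\infty$, the function $\alpha=1+J/(\beta N^2)$ satisfies $\int e^{2\alpha}\de\mathsf W\le C$.

The range of $\omega-\omega'$ on $[0,\beta]$ is covered by $J(\omega)+J(\omega')$ balls of radius $2/N$. Moreover, $\mathsf f(\omega,\omega'+x)$ vanishes unless $x$ lies within distance $R_0/N$ of this range. As $\mathsf W$ and $J$ are translation invariant, averaging over $x\in\Lambda$ gives
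\[
\int|\mathsf f(\omega,\omega')|e^{\alpha(\omega')}\de\mathsf W(\omega')\le\frac C{N^3}\int(J(\omega)+J(\omega'))e^{\alpha(\omega')}\de\mathsf W(\omega')\le\frac{C_1\beta}N\alpha(\omega).
\]
Hence \eqref{eq:KP} holds for the measure $\varrho_1\mathsf W$ with $\varrho_1=N/(C_1\beta)\sim N^{5/3}$, and therefore $\sum_n\varrho_1^n\int|\varphi_n|\de\mathsf W^{\otimes n}\lesssim\varrho_1$.

We have $|\mathsf m|\le\varrho_0\mathsf W$ with $\varrho_0=e^{\beta\mu}\|\phi\|_\infty^2=\tO(N)$. So \eqref{eq:cluster} applies to $\mathsf m$, and
\[
\sum_{n\ge3}\int|\varphi_n|\de|\mathsf m|^{\otimes n}\lesssim(\varrho_0/\varrho_1)^3\varrho_1=\tO(N^{-1/3}).
\]
The terms with $n=1$ and $n=2$ are $e^{\beta\mu}\langle\phi,\phi_\beta\rangle$ and $-\frac12e^{2\beta\mu}\langle\phi^{\otimes2},d_\beta\phi^{\otimes2}\rangle$. Lemma~\ref{lem:two} completes the proof.
\end{proof}

\section{Estimate for the field integral}\label{sec:field}

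In this section we compute $Z_\cG$. With $b=e^{-\beta\nu}-1\in[0,e^A]$ we define
\begin{align}
\Phi_0(\lambda)&=\nu-T\log\int_0^\infty\exp(-bs+\beta\lambda_+s-\beta hs^2)\de s,\label{eq:Phi0}\\
\Phi(\lambda)&=\Phi_+(\nu)-2hN_+(\nu)^2-\lambda_+N_+(\nu)+\Phi_0(\lambda)-T\cB(2\lambda_+).\label{eq:Phi}
\end{align}
We denote by $\mathsf p_\lambda$ the probability measure on $[0,\infty)$ whose density is proportional to the integrand in \eqref{eq:Phi0}.

\begin{proposition}\label{prop:field}
We have $\log Z_\cG=-\beta\Phi(\lambda)+\tO(N^{-1/3})$. Moreover, under the measure $Z_\cG^{-1}\mathds1_\cG\,q(\phi)\de\phi$, the law of $s=e^{\beta\nu}|z|^2$ has total variation distance $\tO(N^{-1/6})$ from $\mathsf p_\lambda$.
\end{proposition}

\subsection{Wick ordering}

Let $\PP$ be the Gaussian probability measure on $\fh_+$ with density proportional to $\exp(-\sum_{p\in P_+}|\hat\psi(p)|^2/c_p)$, where
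\begin{equation}\label{eq:cp}
c_p=\frac1{1-e^{-\beta(p^2-\nu)}}\le1+\frac1{\beta p^2}\le\frac{4\ell^2}{\beta p^2}.
\end{equation}
Its expectation is denoted by $\EE$. Since $\sum_{p\in P_+}c_p\lesssim N\ell^3$, Lemma~\ref{lem:sup} applies to $\psi$ and to its projection onto any set of momenta. In particular, $\PP(\cG_+^c)\le N^{-4}$.

Both $q$ and $\cG$ are invariant under multiplication of $\phi$ by a phase. We may thus take $z\ge0$ and replace $\mathrm dz$ by $e^{-\beta\nu}\mathrm ds$, with $0\le s\le\bar s\coloneqq e^{\beta\nu}N\ell^8$. For $(t,x)\in[0,\beta]\times\Lambda$ we set
\[
\psi_1=e^{\beta\nu/2}\,\overline{e^{t\Delta}\psi},\qquad\psi_2=e^{\beta\nu/2}e^{(\beta-t)\Delta}\psi,\qquad\varrho=(\sqrt s+\psi_1)(\sqrt s+\psi_2).
\]
In this section $[\,\cdot\,]$ denotes the average over $(t,x)$. The reflection $t\mapsto\beta-t$ exchanges $\psi_1$ and $\overline{\psi_2}$, so averages of real symmetric polynomials in $\psi_1,\psi_2$ are real. We have $\EE\psi_1^2=\EE\psi_2^2=0$ and
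\[
n\coloneqq\EE\psi_1\psi_2=\sum_{p\in P_+}\frac1{e^{\beta(p^2-\nu)}-1}.
\]
Because $\beta K^2=\ell^2$, the differences $n-N_+(\nu)$ and $\sum_{p\in P_+}\log c_p+\beta\Phi_+(\nu)$ decay faster than any power of $N$.

Since $0\le\mu-\nu\le C$, Proposition~\ref{prop:Mayer} gives, on $\cG$,
\[
\log q(\phi)=-\|\phi\|_2^2+[\varrho]+\beta(\mu-\nu)[\varrho]-\beta h[\varrho^2]+\tO(N^{-1/3}).
\]
Here $\|\phi\|_2^2-[\varrho]=bs+\sum_p|\hat\psi(p)|^2/c_p$. We put $s_*=\lambda_+/(2h)\lesssim N$, so that $\mu-\nu=2h(s_*+2N_+(\nu))$, and define
\begin{align*}
Q_n(u,v)&=e^{-n\partial_u\partial_v}(uv-s_*)^2=(uv-s_*-2n)^2-2s_*n-2n^2,\\
\cW&=\beta h\,[Q_n(\sqrt s+\psi_1,\sqrt s+\psi_2)].
\end{align*}
Completing the square yields
\begin{equation}\label{eq:logq}
\log q(\phi)=-bs-\sum_{p\in P_+}\frac{|\hat\psi(p)|^2}{c_p}-\cW+\beta h(s_*^2+2s_*n+2n^2)+\tO(N^{-1/3}).
\end{equation}
Consequently,
\begin{equation}\label{eq:ZG}
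\log Z_\cG=-\beta\Phi(\lambda)-\cB(2\lambda_+)+\log(\mathcal J/\mathcal J_0)+\tO(N^{-1/3}),
\end{equation}
where
\[
\mathcal J=\int_0^{\bar s}e^{-bs}\,\EE\big(\mathds1_{\cG_+}e^{-\cW}\big)\de s,\qquad
\mathcal J_0=\int_0^\infty e^{-bs-\beta h(s-s_*)^2}\de s\gtrsim1.
\]

Let $S=-S\subset P_+$, let $\chi_1,\chi_2$ be the parts of $\psi_1,\psi_2$ with momenta in $S$, and let $n_S=\EE\chi_1\chi_2$. Denoting Wick ordering with respect to $\PP$ by colons, we have
\begin{equation}\label{eq:Wick}
Q_n(u+\chi_1,v+\chi_2)=\sum_{j,k=0}^2\frac{\partial_u^j\partial_v^kQ_{n-n_S}(u,v)}{j!\,k!}\,{:}\chi_1^j\chi_2^k{:}\,.
\end{equation}

\begin{lemma}\label{lem:var}
For a bounded deterministic function $f(t,x)$ and $1\le j+k\le4$, we have $\EE\big|[f\,{:}\chi_1^j\chi_2^k{:}]\big|^2\lesssim\gamma_{j+k}[|f|^2]$, where
\[
\gamma_1=\max_{p\in S}c_p,\qquad\gamma_2=\tO(N^{4/3}),\qquad\gamma_3=\tO(N^2),\qquad\gamma_4=\tO(N^3).
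\]
\end{lemma}
\begin{proof}
By Jensen's inequality it suffices to consider a fixed $t$. The covariance of ${:}\chi_1^j\chi_2^k{:}$ between the points $x$ and $x'$ is $j!\,k!\,\Gamma_1(x-x')^j\Gamma_2(x-x')^k$, where the Fourier coefficients of $\Gamma_1$ and $\Gamma_2$ lie between $0$ and $\mathds1_S(p)c_p$. By Parseval's identity, the bound holds with $\gamma_m=\|(\mathds1_Sc)^{*m}\|_\infty$. For $m\ge2$, Young's inequality gives $\gamma_m\le\|\mathds1_{P_+}c\|_{m/(m-1)}^m$. By \eqref{eq:cp} this is $\tO(\beta^{-2})$, $\tO(\beta^{-3})$ and $\tO(\beta^{-4}K)$ for $m=2,3,4$, respectively.
\end{proof}

\subsection{A rough exponential bound}

\begin{lemma}\label{lem:rough}
Uniformly in $s\in[0,\bar s]$, we have $\EE(\mathds1_{\cG_+}e^{-2\cW})\le\exp(\ell^C)$.
\end{lemma}
\begin{proof}
Let $M=\ell^7$ and split $\psi=\psi^<+\psi^>$ according to whether $|p|_\infty\le M$ or not. The Dirichlet kernel of this cube has $L^1$ norm $\lesssim(\log M)^3$. On $\cG_+$ we therefore have $\|\psi^<\|_\infty^2\le N\ell^9$, and $\psi^>$ lies in the convex set $\mathcal C=\{\|\psi^>\|_\infty^2\le N\ell^9\}$. We fix such a $\psi^<$ and regard $\cW$ as a function of the standard real Gaussian vector $\xi$ obtained by normalizing the real and imaginary parts of the Fourier coefficients of $\psi^>$. It suffices to bound $\EE_\xi(\mathds1_{\mathcal C}e^{-2\cW})$.

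We apply \eqref{eq:Wick} with $S=\{p\in P_+\mid|p|_\infty>M\}$, $u=\sqrt s+\psi_1^<$ and $v=\sqrt s+\psi_2^<$. Let $n^<=n-n_S\lesssim M/\beta$ and
\[
\mathcal E=\beta h\,\big[|uv-s_*-2n^<|^2\big].
\]
Since $|\bar u-v|\le\beta\|\Delta\psi^<\|_\infty\lesssim\beta M^2\|\psi^<\|_\infty$, we have $\operatorname{Im}(uv)=\tO(N^{1/3})$. As $\beta h\,n^<(s_*+n^<)=\tO(1)$, the mean of $\cW$ satisfies
\begin{equation}\label{eq:mean}
\EE_\xi\cW=\beta h\,[Q_{n^<}(u,v)]=\mathcal E+\tO(1).
\end{equation}
The coefficients in \eqref{eq:Wick} with $j+k=1$ are bounded by $C(N\ell^9)^{1/2}|uv-s_*-2n^<|$. Those with $j+k=m\ge2$ are $\tO(N^{2-m/2})$. By Lemma~\ref{lem:var} and $\gamma_1\le4\ell^2/(\beta M^2)$, the variance $\sigma^2$ of $\cW$ with respect to $\xi$ obeys
\begin{equation}\label{eq:variance}
\sigma^2\le C\beta hN\ell^9\gamma_1\,\mathcal E+\tO(1)\le C\ell^{-3}\mathcal E+\tO(1).
\end{equation}
On $\mathcal C$, the second derivatives of $Q_n$ at $(\sqrt s+\psi_1,\sqrt s+\psi_2)$ are bounded by $CN\ell^9$. Hence the Hessian of $\cW$ in $\xi$ has operator norm at most $C\beta hN\ell^9\gamma_1\lesssim\ell^{-3}$ there.

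Because $\cW$ is a polynomial of degree four, its Hermite expansion shows that $\EE_\xi|\nabla\cW|^2\le4\sigma^2$. By Chebyshev's inequality and $\PP(\mathcal C^c)\le N^{-4}$, the set
\[
\mathcal A=\mathcal C\cap\{|\cW-\EE_\xi\cW|\le6\sigma\}\cap\{|\nabla\cW|\le6\sigma\}
\]
has probability at least $1/2$. Let $r=\operatorname{dist}(\xi,\mathcal A)$. The Gaussian isoperimetric inequality \cite{Bor} gives $\PP(r>x)\le e^{-x^2/2}$, and thus $\EE_\xi e^{r^2/4}\le2$. For $\xi\in\mathcal C$ we expand $\cW$ around a nearest point of $\mathcal A$. The connecting segment lies in $\mathcal C$, so
\[
\cW(\xi)\ge\EE_\xi\cW-6\sigma(1+r)-r^2/16\ge\EE_\xi\cW-C(1+\sigma^2)-r^2/8.
\]
By \eqref{eq:mean}, \eqref{eq:variance} and $\mathcal E\ge0$, the right-hand side is at least $-\ell^C-r^2/8$. This proves the claim.
\end{proof}

\subsection{The Bogoliubov term and the final estimate}

We now apply \eqref{eq:Wick} with $S=P_+$ and $u=v=\sqrt s$. Let $y=\sqrt{\beta h}\,(s-s_*)$ and $Y=[{:}(\psi_1+\psi_2)^2{:}]$. Since $[\psi_1]=[\psi_2]=0$, we find
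\begin{equation}\label{eq:decomp}
\cW=y^2+\beta hs_*Y+R,\qquad R=yR_2+\sqrt{s/N}\,R_3+R_4,
\end{equation}
with the $s$-independent random variables
\begin{gather*}
R_2=\sqrt{\beta h}\,\big(Y+2[{:}\psi_1\psi_2{:}]\big),\qquad
R_3=2\beta h\sqrt N\,[{:}(\psi_1+\psi_2)\psi_1\psi_2{:}],\\
R_4=\beta h\,[{:}\psi_1^2\psi_2^2{:}].
\end{gather*}
Lemma~\ref{lem:var} and $\beta h\sim N^{-5/3}$ show that
\begin{equation}\label{eq:Rm}
\|R_m\|_{L^2(\PP)}=\tO(N^{-1/6}),\qquad m=2,3,4.
\end{equation}
We absorb the quadratic term in \eqref{eq:decomp} into the measure. Let $Z_Y=\EE e^{-\beta hs_*Y}\ge1$, $\mathrm d\PP_*=Z_Y^{-1}e^{-\beta hs_*Y}\mathrm d\PP$ and $\QQ=\mathsf p_\lambda\otimes\PP_*$.

\begin{lemma}\label{lem:Bog}
We have $\log Z_Y=\cB(2\lambda_+)+\mathcal O(N^{-1/3})$, $\|\mathrm d\PP_*/\mathrm d\PP\|_{L^2(\PP)}\lesssim1$ and $\EE_\QQ R=\tO(N^{-1/3})$.
\end{lemma}
\begin{proof}
If $\lambda\le0$, then $Z_Y=1$, $\PP_*=\PP$ and $\EE_\QQ R=0$. Let $\lambda>0$, so that $\nu=b=0$. We choose an orthonormal basis $(e_p)_{p\in P_+}$ of $\fh_+$ consisting of real functions with $-\Delta e_p=p^2e_p$. Then $\psi=\sum_p\sqrt{c_p/2}\,(\xi_p^++\mathrm i\xi_p^-)e_p$ with independent standard Gaussians $\xi_p^\pm$. Carrying out the average over $(t,x)$ gives
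\[
\beta hs_*Y=\frac12\sum_{p\in P_+}\sum_\pm u_p^\pm\big((\xi_p^\pm)^2-1\big),\qquad
u_p^\pm=\frac\lambda{p^2}\Big(\frac{\beta p^2}{e^{\beta p^2}-1}\pm\frac{1+e^{-\beta p^2}}2\Big).
\]
We have $u_p^+\ge0$ and $|u_p^+-2\lambda/p^2|+|u_p^-|\lesssim\lambda\min\{\beta,p^{-2}\}$. Therefore
\[
\log Z_Y=\frac12\sum_{p\in P_+}\sum_\pm\big(u_p^\pm-\log(1+u_p^\pm)\big)=\cB(2\lambda)+\mathcal O\Big(\sum_{p\in\Lambda_+^*}\frac{\min\{\beta,p^{-2}\}}{p^2}\Big),
\]
and the last sum is of order $\sqrt\beta\sim N^{-1/3}$. The same formula with $2u_p^\pm$ in place of $u_p^\pm$ proves the bound on the density.

Under $\PP_*$ the $\xi_p^\pm$ are independent centered Gaussians with variances $(1+u_p^\pm)^{-1}$. The expectations of $\psi_i\psi_j$ under $\PP_*$ and $\PP$ thus differ by at most $C\lambda\sum_pc_p/p^2=\tO(\lambda/\beta)$. The $\PP_*$-expectation of a monomial that is Wick ordered with respect to $\PP$ is the sum over pairings of products of these differences. Hence
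\[
\EE_*R_2=\tO(\lambda N^{-1/6}),\qquad\EE_*R_3=0,\qquad\EE_*R_4=\tO(N^{-1/3}).
\]
Finally, $y$ has density proportional to $e^{-y^2}$ on $[-\sqrt{\beta h}\,s_*,\infty)$. So $\lambda|\EE_\QQ y|\lesssim\lambda e^{-\beta\lambda^2/(4h)}\lesssim N^{-1/6}$, and the bound on $\EE_\QQ R$ follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
By hypercontractivity, a polynomial $X$ of degree at most four in Gaussian variables satisfies $\|X\|_4\lesssim\|X\|_2$ and $\PP(|X|>x\|X\|_2)\le Ce^{-c\sqrt x}$, see \cite[Theorems~5.10 and~6.7]{Jan}. Let
\[
\mathcal T_+=\cG_+\cap\{|R_m|\le\ell^{C_2}N^{-1/6}\text{ for }m=2,3,4\},\qquad\mathcal T=[0,\bar s]\times\mathcal T_+.
\]
By \eqref{eq:Rm}, Lemma~\ref{lem:rough} and the Cauchy--Schwarz inequality, we can fix $C_2$ so large that $\PP(\mathcal T_+^c)\le2N^{-4}$ and $\EE(\mathds1_{\cG_+\setminus\mathcal T_+}e^{-\cW})\le N^{-3}$ for all $s\le\bar s$. In view of \eqref{eq:decomp}, the two measures
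\begin{equation}\label{eq:measures}
(\mathcal J_0Z_Y)^{-1}\mathds1_{[0,\bar s]\times\cG_+}e^{-bs-\cW}\de s\de\PP\qquad\text{and}\qquad\mathds1_{\mathcal T}\,e^{-R}\de\QQ
\end{equation}
then differ by $\mathcal O(N^{-1})$ in total variation.

Since $b\ge0$, $s_*\ge0$ and one of the two vanishes, we have $\QQ(|y|>x)\lesssim e^{-x^2}$. The condition $s>\bar s$ implies $y\ge N^{1/6}$. With the density bound in Lemma~\ref{lem:Bog} we obtain $\QQ(\mathcal T^c)\lesssim N^{-2}$ and $\EE_\QQ R^2\lesssim1$. On $\mathcal T$ we have $|R|\le\delta(1+|y|)$ with $\delta=\tO(N^{-1/6})$. The inequalities $|e^{-R}-1+R|\le R^2e^{|R|}$ and $|e^{-R}-1|\le|R|e^{|R|}$ now give
\[
\EE_\QQ(\mathds1_{\mathcal T}e^{-R})=1-\EE_\QQ R+\tO(N^{-1/3}),\qquad\EE_\QQ|\mathds1_{\mathcal T}e^{-R}-1|=\tO(N^{-1/6}).
\]
The first estimate and Lemma~\ref{lem:Bog} show that $\log(\mathcal J/\mathcal J_0)=\cB(2\lambda_+)+\tO(N^{-1/3})$. With \eqref{eq:ZG} this is the first claim. The second estimate, \eqref{eq:logq} and \eqref{eq:measures} prove the second claim.
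\end{proof}

\section{Estimates for the Gibbs state}\label{sec:apriori}

The following proposition provides the upper bound for the partition function, and hence the lower bound for the free energy.

\begin{proposition}\label{prop:apriori}
The partition function $Z=Z(\mu(\lambda))$ is finite, and $0\le1-Z_\cG/Z=\tO(N^{-1/3})$.
\end{proposition}

We write $\langle\,\cdot\,\rangle=\tr[\,\cdot\;G_\mu]$. For operators between $L^2$ spaces, $X\preceq X'$ means that $X'-X$ maps nonnegative functions to nonnegative functions. If both operators are trace class, this implies $\tr X\le\tr X'$. Dropping interactions in \eqref{eq:FK} shows that
\begin{equation}\label{eq:dom}
0\preceq e^{-tH_n}\preceq(e^{t\Delta})^{\otimes k}\otimes e^{-tH_{n-k}}.
\end{equation}

\subsection{The particle number and the correlation functions}

Let $Z_n$ be the trace of $e^{-\beta H_n}$ over $L^2_{\mathrm s}(\Lambda^n)$, and let $Z_n^0$ be the same quantity for $V=0$. The next lemma is proved in Appendix~\ref{app:large}.

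\begin{lemma}\label{lem:large}
For every $L>0$ there is $C_L$ such that $Z_n\le2e^{-L\beta n}Z_n^0$ for all large $N$ and all $n\ge C_LN$.
\end{lemma}

A state of $n$ free bosons is determined by the occupation numbers of the nonzero modes, whose sum is at most $n$. As $\nu\le0$, this gives $e^{\beta\nu n}Z_n^0\le e^{-\beta\Phi_+(\nu)}$. On the other hand, $Z\ge Z_\cG\gtrsim e^{-\beta\Phi_+(\nu)}$ by Proposition~\ref{prop:field}, since $\beta\Phi_0\le C$. We apply Lemma~\ref{lem:large} with a constant $L\ge\mu-\nu+1$. It shows that $Z<\infty$ and that $e^{\beta\mu n}Z_n/Z\lesssim e^{-\beta n}$ for $n\ge C_LN$. Hence
\begin{equation}\label{eq:moments}
\langle\cN^k\rangle\le(CkN)^k\qquad\text{for all }k\ge1.
\end{equation}

\begin{lemma}\label{lem:Ruelle}
Let $k\ge1$ and let $f_1,\dots,f_k,f_1',\dots,f_k'\in L^2(\Lambda)$ have $L^1$ norms at most $1$. Then
\begin{equation}\label{eq:normal}
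|\langle a^*(f_1)\cdots a^*(f_k)a(f_1')\cdots a(f_k')\rangle|\le(CkN)^k.
\end{equation}
If in addition their $L^2$ norms are $\lesssim\sqrt N$, then
\begin{equation}\label{eq:antinormal}
|\langle a(f_1')\cdots a(f_k')a^*(f_1)\cdots a^*(f_k)\rangle|\le(CkN)^k.
\end{equation}
The constants do not depend on $k$.
\end{lemma}
\begin{proof}
The reduced density matrices of $G_\mu$ have nonnegative kernels. For \eqref{eq:normal} we may therefore assume that all functions are nonnegative. For $f\ge0$, \eqref{eq:dom} implies $a(f)G_\mu\preceq e^{\beta\mu}G_\mu a(e^{\beta\Delta}f)$. We write the monomial in \eqref{eq:normal} as $Xa(f)$. Since $X\succeq0$, cyclicity of the trace gives
\[
\langle Xa(f)\rangle\le e^{\beta\mu}\langle a(e^{\beta\Delta}f)X\rangle=e^{\beta\mu}\langle Xa(e^{\beta\Delta}f)\rangle+e^{\beta\mu}\sum_{i=1}^k\langle e^{\beta\Delta}f,f_i\rangle\langle X_i\rangle,
\]
where $X_i$ is $X$ with the factor $a^*(f_i)$ removed. We iterate this inequality $m=\lceil T\rceil$ times. For $1\le j\le m$ we have $e^{j\beta\mu}\le C$, because $\mu\le C$. We also have the pointwise bound $e^{j\beta\Delta}f\le C(j\beta)^{-3/2}$. Thus $e^{m\beta\Delta}f\le C$ and $\sum_{j\le m}e^{j\beta\Delta}f\le CN$, which yields
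\[
\langle Xa(f)\rangle\le C\langle Xa_0\rangle+CN\sum_{i=1}^k\langle X_i\rangle.
\]
Taking adjoints gives the same rule for a creation operator. The constant function $1$ satisfies our assumptions, so the rule applies again to each monomial on the right-hand side. We use it in turn for each of the $2k$ original factors that has not yet been removed. This bounds the left-hand side of \eqref{eq:normal} by
\[
C^{2k}\sum_{j=0}^k\binom{2k}j(kN)^j\langle(a_0^*)^{k-j}a_0^{k-j}\rangle,
\]
and \eqref{eq:normal} follows from \eqref{eq:moments}. By normal ordering and \eqref{eq:normal}, the left-hand side of \eqref{eq:antinormal} is at most $\sum_j\binom kj^2j!\,(CN)^j(CkN)^{k-j}$. This proves \eqref{eq:antinormal}.
\end{proof}

\subsection{The number of particles with high momentum}

\begin{lemma}\label{lem:high}
We have $\langle\cN^>\rangle=\tO(N^{-1/3})$.
\end{lemma}
\begin{proof}
We compare the semigroup with one in which the first particle moves freely. Let $\tau=\beta/4$ and define the self-adjoint operator
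\[
D_n=e^{\tau\Delta}\otimes e^{-\tau H_{n-1}}-e^{-\tau H_n}
\]
on $L^2(\Lambda^n)$. Let $S_n$ be the projection onto $L^2_{\mathrm s}(\Lambda^n)$, and let $\pi^>$ project the first particle onto momenta outside $P$. Then
\[
Z\langle\cN^>\rangle=\sum_nne^{\beta\mu n}\|\pi^>e^{-\tau H_n}e^{-\tau H_n}S_n\|_{\mathrm{HS}}^2.
\]
We insert the definition of $D_n$ for the left factor $e^{-\tau H_n}$ and obtain $Z\langle\cN^>\rangle\le2\Sigma_1+2\Sigma_2$, where
\begin{align*}
\Sigma_1&=\sum_{p\notin P}e^{-2\tau p^2}\sum_ne^{\beta\mu n}\|e^{-\tau H_{n-1}}a_pe^{-\tau H_n}S_n\|_{\mathrm{HS}}^2,\\
\Sigma_2&=\sum_nne^{\beta\mu n}\tr\big[S_ne^{-\tau H_n}D_n^2e^{-\tau H_n}\big].
\end{align*}
By H\"older's inequality for Schatten norms, the squared norm in $\Sigma_1$ is at most $n(Z_{n-1}Z_n)^{1/2}$. With \eqref{eq:moments} we get $\Sigma_1\lesssim ZN\sum_{p\notin P}e^{-\beta p^2/2}\lesssim Z/N$.

For $\Sigma_2$ we use \eqref{eq:FK} and the inequality $1-\prod_jx_j\le\sum_j(1-x_j)$ for $x_j\in[0,1]$. They give
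\[
0\preceq D_n\preceq\sum_{j=2}^nd_\tau^{(1j)}\otimes e^{-\tau H_{n-2}},
\]
where $d_\tau^{(1j)}$ acts on the particles $1,j$ and $H_{n-2}$ on all others. In $D_n^2$ we separate the terms with equal indices $j$ from those with distinct ones. With \eqref{eq:dom} we decouple the two or three distinguished particles from the rest, in all four factors. By permutation symmetry,
\[
\Sigma_2\le\sum_{k=2,3}\sum_{n\ge k}\frac{n!\,e^{\beta\mu n}}{(n-k)!}\tr\Big[S_n\Big((e^{\tau\Delta})^{\otimes k}M_k(e^{\tau\Delta})^{\otimes k}\otimes e^{-\beta H_{n-k}}\Big)\Big].
\]
Here $M_2=d_\tau^2$ and $M_3=(d_\tau^{(12)}e^{\tau\Delta_3})(d_\tau^{(13)}e^{\tau\Delta_2})$ have nonnegative kernels. In terms of the heat kernel $f_x=e^{\tau\Delta}\delta_x$, the right-hand side equals
\[
Z\sum_{k=2,3}e^{k\beta\mu}\int_{\Lambda^{2k}}M_k(x;x')\,\langle a(f_{x_1'})\cdots a(f_{x_k'})a^*(f_{x_1})\cdots a^*(f_{x_k})\rangle\de x\de x'.
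\]
Since $\|f_x\|_1=1$ and $\|f_x\|_2^2\lesssim N$, the bound \eqref{eq:antinormal} applies. The function $d_\tau1$ depends only on $x_1-x_2$, so $\langle1,M_31\rangle=\langle1,d_\tau1\rangle^2$. Lemma~\ref{lem:two} with $\phi=1$ finally gives
\[
\Sigma_2/Z\lesssim N^2\|d_\tau1\|_2^2+N^3\langle1,d_\tau1\rangle^2=\tO(N^{2-7/3}+N^{3-10/3})=\tO(N^{-1/3}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
By \eqref{eq:complete}, the measure $\mathrm d\mathsf m=Z^{-1}q(\phi)\de\phi$ on $\fh$ has total mass $\langle\Pi\rangle\ge1-\langle\cN^>\rangle$. For $x\in\Lambda$, let $f=\sum_{p\in P}e^{\mathrm ip\cdot(\,\cdot\,-x)}$ be the Dirichlet kernel. Then $a(f)\Omega_\phi=\phi(x)\Omega_\phi$ for $\phi\in\fh$, and we have $\|f\|_1\lesssim\ell^3$ and $\|f\|_2^2\lesssim N\ell^3$. From \eqref{eq:complete} and \eqref{eq:antinormal} we obtain
\[
\int|\phi(x)|^{2k}\de\mathsf m=\langle a(f)^k\,\Pi\,a^*(f)^k\rangle\le\langle a(f)^ka^*(f)^k\rangle\le(CkN\ell^6)^k.
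\]
Lemma~\ref{lem:sup} shows that $\mathsf m(\fh\setminus\cG)\le N^{-4}$. Thus $1\ge Z_\cG/Z\ge1-\langle\cN^>\rangle-N^{-4}$, and Lemma~\ref{lem:high} completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Let $\mathcal L(\lambda)=\mu(\lambda)N+\Phi(\lambda)$. Propositions~\ref{prop:field} and~\ref{prop:apriori} show that, uniformly in $\lambda\in I$,
\begin{equation}\label{eq:pressure}
\mu(\lambda)N-T\log Z(\mu(\lambda))=\mathcal L(\lambda)+\tO(N^{1/3}).
\end{equation}
Denote by $F_*$ the right-hand side of \eqref{eq:main} without the remainder. It remains to maximize the explicit function $\mathcal L$, which we do in Appendix~\ref{app:Legendre}.

\begin{lemma}\label{lem:Legendre}
If the constant $A$ is large enough, then $\max_I\mathcal L=F_*+\mathcal O(N^{1/3})$, and $\mathcal L\le F_*-cN$ at both endpoints of $I$. If $N_0^2\ge T/h$, then moreover $|\lambda_*-2hN_0|\le T/N_0$ and
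\begin{equation}\label{eq:coercive}
\mathcal L(\lambda)\le F_*-cN(\lambda_+-\lambda_*)^2+CN^{1/3}\qquad\text{for all }\lambda\in I.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:pressure} and Lemma~\ref{lem:Legendre}, the maximum of $\mu N-T\log Z(\mu)$ over the interval $\mu(I)$ equals $F_*+\tO(N^{1/3})$ and is attained in its interior. The maximizer $\mu_N=\mu(\lambda_N)$ is therefore a critical point, and \eqref{eq:Legendre} proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use the function $\Psi^{\mathrm c}$ from Appendix~\ref{app:Legendre}, whose maximum is $F^{\BEC}=\Psi^{\mathrm c}(\lambda_*)$. For $\kappa>1$ we have $\lambda_*\ge hN_0\sim1$. For $\lambda\ge hN_0$, extending the Gaussian integral in $\Psi^{\mathrm c}(\lambda)$ to $\mathbb R$ costs $\mathcal O(e^{-cN^{1/3}})$. Hence $F^{\BEC}=hN_0^2+\frac T2\log(\beta h/\pi)+\mathcal O(1)$. Since $F_0^{\BEC}=\mathcal O(T\ell)$, the first entry attains the minimum in \eqref{eq:main}.

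For $\kappa<1$ we have $N_0\sim1$, and $F^{\BEC}\ge F_0^{\BEC}$ by \eqref{eq:a} and \eqref{eq:b}. The minimum is thus $F_0^{\BEC}+\mathcal O(1)$, and the Bogoliubov term is $\mathcal O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:state}]
Here $N_0\sim N$. Since $\mathcal L(\lambda_N)=F_*+\tO(N^{1/3})$ and $\lambda_*\sim1$, the bound \eqref{eq:coercive} implies $\lambda_N=\lambda_*+\tO(N^{-1/3})$. In particular, $\lambda_N>0$. By \eqref{eq:ideal} we have $N_+(0)=N-N_0+\mathcal O(N^{1/3})$. Inserting this into \eqref{eq:mu} gives the formula for $\mu_N$.

By completeness of the coherent states over $\fh_+$,
\[
\tr[(|z\rangle\langle z|\otimes\mathds1)G_{\mu_N}]\ge Z^{-1}\int_{\fh_+}(\mathds1_\cG\,q)(z+\psi)\de\psi.
\]
The left-hand side integrates to one, so the two sides differ by $\tO(N^{-1/3})$ in $L^1(\mathbb C)$ by Proposition~\ref{prop:apriori}. The right-hand side is radial. By Proposition~\ref{prop:field}, the distribution of $|z|^2$ that it defines is within $\tO(N^{-1/6})$ of $\mathsf p_{\lambda_N}$. The law of $|z|^2$ under the radial density $g$ is $\mathsf p_{\lambda_*}$. These two measures are Gaussians of the same width $\sim N^{5/6}$, restricted to $[0,\infty)$, with positive centers that differ by $\tO(N^{2/3})$. Their distance in total variation is therefore $\tO(N^{-1/6})$.
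\end{proof}

\appendix
\begin{center}\Large\textsc{--- Appendix ---}\end{center}

\section{Properties of the two-body semigroup}\label{app:two}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
We prove the lemma for bounded $V$, with constants that depend on $V$ only through $R_0\ge\mathfrak a$. The general case follows by approximating $V$ with $\min\{V,k\}$. The semigroups then converge strongly. The scattering lengths converge as well, by weak lower semicontinuity in the variational principle $4\pi\mathfrak a=\inf\{\int|\nabla f|^2+\frac12V|f|^2\mid1-f\in\dot H^1(\mathbb R^3)\}$.

Let $f$ solve $2\Delta f=V_Nf$ on $\mathbb R^3$ with $f\to1$ at infinity, see \cite[Appendix~C]{LSSY}. The function $U=V_Nf$ is nonnegative, radial and supported in $\{|x|\le R_0/N\}$, with $\int U=8\pi\aN=2h$. By Newton's theorem, $0\le1-f\le\aN/|x|$ and $|\nabla f|\le\aN/|x|^2$. Let $\chi$ be a smooth radial cutoff that equals one for $|x|\le1$ and zero for $|x|\ge2$, and set $w(x)=\chi(x/\sqrt\beta)(1-f(x))$. We regard $w$ and $U$ as functions of $x_1-x_2\in\Lambda$.

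Assume $\|\phi\|_\infty=1$, and let $u_t=\phi_t^{\otimes2}$ and $H^0=-\Delta_1-\Delta_2$. Since $V_N(1-w)=U$, we have
\begin{equation}\label{eq:rt}
\begin{split}
r_t\coloneqq(\partial_t+H_2)\big((1-w)u_t\big)&=Uu_t-(\partial_t+H^0)(wu_t)\\
&=(U+2\Delta w)u_t+2\nabla w\cdot(\nabla_1-\nabla_2)u_t.
\end{split}
\end{equation}
The function $U+2\Delta w$ is supported in $\{\sqrt\beta\le|x|\le2\sqrt\beta\}$ and bounded by $C\aN\beta^{-3/2}$. The vector $(\nabla_1-\nabla_2)u_t$ vanishes for $x_1=x_2$, so Bernstein's inequality bounds it by $CK^2|x_1-x_2|$. Hence $|r_t|\lesssim\aN K^2|x_1-x_2|^{-1}\mathds1(|x_1-x_2|\le2\sqrt\beta)$, and
\[
\|wu_t\|_2+\beta\|r_t\|_2\lesssim\eta\coloneqq\ell^2N^{-1}\beta^{1/4}=\tO(N^{-7/6}).
\]
Duhamel's formula for $(1-w)u_t$ can be written as
\begin{equation}\label{eq:Duhamel}
d_\tau u_0=wu_\tau-e^{-\tau H_2}wu_0+\int_0^\tau e^{-(\tau-t)H_2}r_t\de t.
\end{equation}
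This proves the first claim, $\|d_\tau u_0\|_2\lesssim\eta$.

We now take the inner product of \eqref{eq:Duhamel} with $u_0$. By the first claim, replacing $H_2$ by $H^0$ on the right-hand side costs $\mathcal O(\eta^2)$. By the first line of \eqref{eq:rt},
\[
wu_\tau-e^{-\tau H^0}wu_0=\int_0^\tau e^{-(\tau-t)H^0}(Uu_t-r_t)\de t.
\]
The terms containing $r_t$ cancel, and we are left with
\[
\langle u_0,d_\tau u_0\rangle=\int_0^\tau\langle u_{\tau-t},Uu_t\rangle\de t+\mathcal O(\eta^2).
\]
By Bernstein's inequality, replacing $U$ with $2h\delta(x_1-x_2)$ changes the integral by $\mathcal O(\beta hK/N)=\tO(N^{-7/3})$.
\end{proof}

\section{Estimate for large particle numbers}\label{app:large}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
By the Feynman--Kac formula,
\[
Z_n/Z_n^0=\mathbf E\exp\Big(-\sum_{i<j}\int_0^\beta V_N(\omega_i-\omega_j)\de t\Big)
\]
for the following probability measure. One first chooses a permutation $\sigma$, points $x_i\in\Lambda$ and displacements $y_i\in\mathbb R^3$ with $x_i+y_i=x_{\sigma(i)}$ modulo $\mathbb Z^3$, with weight $(n!\,Z_n^0)^{-1}\prod_i(4\pi\beta)^{-3/2}e^{-y_i^2/(4\beta)}$. Given these, the $\omega_i$ are independent Brownian bridges in $\mathbb R^3$ from $x_i$ to $x_i+y_i$, projected to $\Lambda$.

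Let $\delta>0$ be a small constant and $r=\delta\sqrt\beta$. We call an index $i$ slow if $|y_i|\le\sqrt\beta/\delta$. Since $Z_n^0$ decreases with $\beta$,
\[
\mathbf E\,e^{\sum_iy_i^2/(8\beta)}=2^{3n/2}Z_n^0(2\beta)/Z_n^0(\beta)\le2^{3n/2}.
\]
So the probability that fewer than $n/2$ indices are slow is at most $2^{3n/2}e^{-n/(16\delta^2)}\le e^{-n}$. We divide $\Lambda$ into $\mathcal O(\delta^{-3}N)$ cubes of diameter at most $r$. If at least $n/2$ indices are slow and $n\ge C\delta^{-3}N$, there are at least $n/8$ disjoint pairs of slow indices whose starting points share a cube.

We condition on $\sigma$, the $x_i$ and the $y_i$, and consider such a pair $i,j$. For $t\in[r^2/2,r^2]$, the difference $X_t=\omega_i(t)-\omega_j(t)\in\mathbb R^3$ is Gaussian, with mean of length at most $3r$ and variance $\sim r^2$. For $0<\epsilon\le1$ let
\[
\mathcal U=\epsilon\int_{r^2/2}^{r^2}N^2\min\{V(NX_t),1\}\de t,
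\]
which is a lower bound for the interaction of the pair. As $V$ is not zero almost everywhere, $\mathbf E\,\mathcal U\ge c\epsilon/(Nr)$, with $c$ independent of $\delta$. For $t<t'\le\beta/2$, the transition density of $X$ from time $t$ to time $t'$ is at most $C(t'-t)^{-3/2}$. The Markov property thus gives
\[
\mathbf E\,\mathcal U^2\le C\epsilon\,\mathbf E\,\mathcal U\int_0^\infty\min\{N^2,N^{-1}t^{-3/2}\}\de t\le\mathbf E\,\mathcal U
\]
for a small $\epsilon$ independent of $\delta$ and $N$. Hence $\mathbf E\,e^{-\mathcal U}\le1-\frac12\mathbf E\,\mathcal U\le e^{-c\beta/\delta}$, where we used $N\beta^{3/2}\sim1$.

The disjoint pairs are conditionally independent, and all other interactions may be dropped. We conclude that $Z_n/Z_n^0\le e^{-n}+e^{-c\beta n/(8\delta)}$. The claim follows by choosing $\delta$ small, depending on $L$.
\end{proof}

\section{Properties of the effective functional}\label{app:Legendre}

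This appendix contains the proof of Lemma~\ref{lem:Legendre}. Note that $hT^2\sim N^{1/3}$, and that $\cB(0)=0$ and $0\le\cB'(u)\lesssim u$.

\emph{Step 1: Separating the condensate.} Let $E_0=F_0^++2h(N^2-N_0^2)$, so that
\[
F_*=E_0+\min\{F^{\BEC},F_0^{\BEC}+2hN_0^2\}-T\cB(4hN_0).
\]
Let $m=m(\nu)=N_+(\nu)-N_+(\mu_0)$ and $D=\int_{\mu_0}^\nu m(\nu')\de\nu'$. Then $N-N_+(\nu)=N_0-m$ and $\nu N+\Phi_+(\nu)=F_0^++\nu N_0-D$. With $\Psi(\lambda)=\lambda N_0+\Phi_0(\lambda)$ we find
\begin{equation}\label{eq:L}
\mathcal L(\lambda)=E_0+\Psi(\lambda)-T\cB(2\lambda_+)+\mathcal R(\lambda),\qquad\mathcal R=(4hN_0-\lambda_+)m-2hm^2-D.
\end{equation}
By \eqref{eq:ideal}, $m$ has the sign of $\nu-\mu_0$, and
\begin{equation}\label{eq:mD}
|m|\lesssim T|\nu-\mu_0|,\qquad0\le D\lesssim T(\nu-\mu_0)^2.
\end{equation}
Since $\lambda_+m\ge0$ and $\nu-\mu_0\le T/N_0$, this implies
\begin{equation}\label{eq:R}
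\mathcal R(\lambda)\le ChT^2\qquad\text{for all }\lambda.
\end{equation}

\emph{Step 2: Bounds for $\Psi$ and $\lambda_*$.} The concave function
\[
\Psi^{\mathrm c}(\lambda)=\lambda N_0-T\log\int_0^\infty e^{\beta(\lambda s-hs^2)}\de s
\]
attains its maximum $F^{\BEC}$ at $\lambda_*$. We have $\beta|\nu|\le b\le\beta|\nu|e^{\beta|\nu|}$. Inserting this into \eqref{eq:Phi0}, and substituting $s'=e^{\beta|\nu|}s$ for the upper bound, we get
\begin{equation}\label{eq:a}
\Psi^{\mathrm c}(\lambda)+\nu\le\Psi(\lambda)\le\Psi^{\mathrm c}(\lambda)\le F^{\BEC}.
\end{equation}
Jensen's inequality with respect to the exponential distribution of mean $e^{\beta\nu}(N_0+1)$ gives
\[
\Psi(\lambda)\le\nu N_0+T(1-e^{\beta\nu})(N_0+1)-T\log(N_0+1)-T+2h(N_0+1)^2.
\]
The right-hand side is largest for $\nu=\mu_0$. This proves the first bound in
\begin{equation}\label{eq:b}
\Psi(\lambda)\le F_0^{\BEC}+2hN_0^2+C,\qquad\Psi(\mu_0)\ge F_0^{\BEC}.
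\end{equation}
The second follows by dropping $\beta hs^2$ in \eqref{eq:Phi0}.

Let $m_2$ be the second moment of the probability density on $[0,\infty)$ proportional to $\rho(s)=e^{\beta(\lambda_*s-hs^2)}$. Its mean is $N_0$. Among log-concave densities on $[0,\infty)$ with given mean, the exponential one has the largest second moment, so $N_0^2\le m_2\le2N_0^2$. The relations $\int_0^\infty(s\rho)'=0$ and $\int_0^\infty\rho'<0$ read $\lambda_*N_0=2hm_2-T$ and $\lambda_*<2hN_0$. Hence
\begin{equation}\label{eq:c}
2hN_0-T/N_0\le\lambda_*\le\min\{2hN_0,\ 4hN_0-T/N_0\}.
\end{equation}
As $N_0\gtrsim1$, both $\mu_0$ and $\lambda_*$ lie in $I$ for large $A$.

\emph{Step 3: The case $N_0^2\ge T/h$.} By \eqref{eq:c}, we have $hN_0\le\lambda_*\le2hN_0$ and $|\lambda_*-2hN_0|\le T/N_0$. It follows that $T|\cB(2\lambda_*)-\cB(4hN_0)|\lesssim hT^2$. From \eqref{eq:mD} we get $\mathcal R(\lambda_*)\ge-CT\mu_0^2\ge-ChT^2$. Moreover, $\Psi(\lambda_*)=F^{\BEC}$, so by \eqref{eq:b} the minimum in $F_*$ equals $F^{\BEC}+\mathcal O(1)$. Thus $\mathcal L(\lambda_*)=F_*+\mathcal O(hT^2)$.

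For $\lambda\ge0$, the variance of $\mathsf p_\lambda$ is at least $c/(\beta h)$, that is, $(\Psi^{\mathrm c})''\le-c/h$. Since $\Psi^{\mathrm c}$ is increasing on $(-\infty,\lambda_*]$, we obtain
\[
\Psi(\lambda)\le\Psi^{\mathrm c}(\lambda_+)\le F^{\BEC}-\frac c{2h}(\lambda_+-\lambda_*)^2
\]
for all $\lambda\in I$. In addition,
\[
T|\cB(2\lambda_+)-\cB(2\lambda_*)|\le CT|\lambda_+-\lambda_*|\le\frac c{4h}(\lambda_+-\lambda_*)^2+ChT^2.
\]
Together with \eqref{eq:L} and \eqref{eq:R}, this proves \eqref{eq:coercive} and the formula for $\max_I\mathcal L$.

\emph{Step 4: The case $N_0^2<T/h$.} Now $T\cB(4hN_0)\lesssim hT^2$. The bound $\mathcal L\le F_*+ChT^2$ follows from \eqref{eq:R}, \eqref{eq:a}, \eqref{eq:b} and $\cB\ge0$. For the lower bound on the maximum we distinguish two cases.

If $N_0\le T$, we use $\mathcal R(\mu_0)=0$ and \eqref{eq:b} to find $\mathcal L(\mu_0)\ge E_0+F_0^{\BEC}\ge F_*-2hT^2$.

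If $N_0>T$, we choose $\lambda=\lambda_*$. By \eqref{eq:c} and $\mu_0=-T\log(1+1/N_0)$, both $\lambda_*+T/N_0$ and $\mu_0+T/N_0$ lie in $[0,4\sqrt{hT}]$. Hence $|\nu-\mu_0|+\lambda_+\lesssim\sqrt{hT}$, and \eqref{eq:mD} gives $|\mathcal R|+T\cB(2\lambda_+)\lesssim hT^2$. Since $\nu\ge-T/N_0\ge-1$, we also have $\Psi(\lambda_*)\ge F^{\BEC}-1$ by \eqref{eq:a}. Thus $\mathcal L(\lambda_*)\ge F_*-ChT^2$.

\emph{Step 5: The endpoints.} By \eqref{eq:a} and \eqref{eq:b}, $F^{\BEC}\ge F_0^{\BEC}\ge-CT\ell$. So $F_*\ge E_0-CT\ell$. For large $A$ we have $\Psi(A)\le AN_0-A^2/(4h)\le-N$, and hence $\mathcal L(A)\le E_0-N+ChT^2$.

By \eqref{eq:ideal} we may also assume that $N_+(-AT/2)\le N_+(\mu_0)/2$, where $N_+(\mu_0)\sim N$. At $\lambda=-AT$ we then have $m<0$ and $D\gtrsim NT$. With \eqref{eq:b} this gives $\mathcal L(-AT)\le E_0+CN-cNT$, which completes the proof. \qed

\end{document}
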